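\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Au}{\tilde{\mathcal A}}
\newcommand{\Ma}{\tilde{\mathcal M}}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Ra}{\mathcal R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Aubry sets are typically periodic\\ in two degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $L$ be an autonomous Tonelli Lagrangian on a closed surface. For almost every smooth potential added to $L$, and almost every cohomology class, the Aubry set equals the Mather set and is a fixed point, a periodic orbit or an invariant torus. When $L$ is smooth we prove Ma\~n\'e's conjecture in the $C^\infty$ topology, on every closed surface. Without perturbing $L$, we extend Massart's theorem on Aubry sets and Mather sets from periodic Mather sets to those of box dimension less than $5/3$.
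\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Mather's theory \cite{Mather} attaches two compact invariant sets to a Tonelli Lagrangian and a cohomology class. The Mather set carries the minimizing measures. The Aubry set, which contains it, governs the critical Hamilton--Jacobi equation \cite{Fathi}. Ma\~n\'e \cite{Mane} conjectured that, after the addition of a generic smooth potential, there is only one minimizing measure and it lives on a periodic orbit or a fixed point.

On a surface, Massart \cite{AvsM} showed that the two sets agree for almost all the classes whose Mather set is made of periodic orbits other than fixed points. In that theorem periodicity is a hypothesis. The following is known about periodicity itself.
\begin{itemize}
\item Figalli and Rifford \cite{FR} obtained it by $C^1$-small potentials, in any dimension.
\item Contreras \cite{Contreras}, building on his work with Figalli and Rifford \cite{CFR}, proved Ma\~n\'e's conjecture on surfaces in the $C^2$ topology.
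\item The weaker conjecture in which the cohomology class may also be perturbed is due, on surfaces, to Massart (see \cite{ijm} and the account in \cite{Two}).
\end{itemize}
An example in \cite{Two} shows that the usual method, which makes a nearby periodic orbit minimizing by digging a channel along it, fails in the $C^4$ topology.

In this paper periodicity becomes a conclusion, with potentials that are small in the $C^\infty$ topology. We dig no channel. The critical value is a convex function of the potential, so it is twice differentiable almost everywhere on each line. We show that this is incompatible with a Mather set whose cross-section is a Cantor set. Invariant tori are then removed by a separate argument.

\subsection{Definitions and precise statements}
Throughout, $M$ is a closed connected surface, orientable or not. A Tonelli Lagrangian $L$ is a $C^2$ function on $TM$ which, in each fiber, is superlinear and has positive definite Hessian. We write $H$ for its Hamiltonian.

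Among the compactly supported probability measures invariant under the Euler--Lagrange flow, those which minimize $\int L\,d\mu$ are called minimizing, and the minimum is denoted $-\alpha(L)$. The Mather set $\Ma(L)$ is the closure of the union of their supports. The Aubry set $\Au(L)$ is the set of velocities of Ma\~n\'e's static curves \cite{Mane,Fathi}. Both sets project injectively to $M$, and we drop the tilde for the projections.

If $\omega$ is a closed one-form of class $c$, the corresponding objects for $L-\omega$ are denoted $\alpha_L(c)$, $\Ma_L(c)$, $\Au_L(c)$. The function $\alpha_L$ is convex, and its subgradients at $c$ are the homology classes of the $c$-minimizing measures. For $h\in H_1(M,\R)$, let $\mathcal L(h)$ be the set of $c$ at which $h$ is a subgradient. We call $h$ 1-irrational if it is a real multiple of an integer class. We shall use two earlier results.

\begin{proposition}[\cite{CMP}, Proposition 2.1]\label{CMP}
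If a $c$-minimizing measure has a 1-irrational homology class, its support consists of periodic orbits and fixed points.
\end{proposition}

\begin{theorem}[Massart \cite{AvsM}]\label{Massart}
Let $h$ be 1-irrational, let $c$ lie in the relative interior of $\mathcal L(h)$, and assume that $\Ma_L(c)$ contains no fixed point. Then $\Au_L(c)=\Ma_L(c)$, and this set is a union of periodic orbits.
\end{theorem}

Our main theorem dispenses with both the rationality and the absence of fixed points. In Section \ref{curves} we define a compactly supported probability measure $\PP$ on $C^\infty(M)$. It depends only on $M$, and it charges every neighborhood of zero.

\begin{theorem}\label{main}
Assume
\begin{itemize}
\item $M$ is a closed surface
\item $L$ is a Tonelli Lagrangian on $M$
\item $c$ is any cohomology class.
\end{itemize}
Then for $\PP$-almost every $f$ we have $\Au_{L+f}(c)=\Ma_{L+f}(c)$, and this set is either
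\begin{itemize}
\item one fixed point
\item or one periodic orbit
\item or a Lipschitz graph over $M$ on which the flow is minimal, in which case $M$ is the torus.
\end{itemize}
Moreover, for $\PP$-almost every $f$ this holds for Lebesgue-almost every $c$.
\end{theorem}

Since $L$ may be replaced with $L+f_0$, the good potentials are prevalent in the sense of \cite{HSY}, and in particular dense. The third case cannot be omitted (Section \ref{examples}). It is, however, negligible in the topological sense, and this gives Ma\~n\'e's conjecture in two degrees of freedom.

\begin{theorem}\label{mane}
Assume
\begin{itemize}
\item $M$ is a closed surface
\item $L$ is a $C^\infty$ Tonelli Lagrangian on $M$
\item $c$ is any cohomology class, and $2\le k\le\infty$.
\end{itemize}
Then for $f$ in an open and dense subset of $C^k(M)$, we have $\Au_{L+f}(c)=\Ma_{L+f}(c)$, and this set is one hyperbolic periodic orbit or one hyperbolic fixed point.
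\end{theorem}

Our last result involves no perturbation. As a periodic orbit has dimension one, it contains the Lebesgue-almost everywhere form of Massart's theorem.

\begin{theorem}\label{every}
Let $L$ be any Tonelli Lagrangian on a closed surface. Let $\mathcal C$ be the set of classes $c$ such that
\begin{itemize}
\item $\Ma_L(c)$ contains no fixed point
\item $\mathcal M_L(c)$ contains a nonempty compact invariant set of upper box dimension less than $5/3$.
\end{itemize}
Then for Lebesgue-almost every $c\in\mathcal C$ we have $\Au_L(c)=\Ma_L(c)$, and this set is a union of periodic orbits.
\end{theorem}

We do not know whether, for a fixed $L$, the equality $\Au_L(c)=\Ma_L(c)$ holds for almost every $c$ without fixed points when the dimension hypothesis is dropped. For twist maps, Shi and Xue \cite{SX} proved that almost every class has a rational rotation number, assuming uniform hyperbolicity.

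Several ingredients have precedents. Generic equality of the Aubry and Mather sets in a given class is due to Contreras and Paternain \cite{CP}. Convexity in the potential is exploited in \cite{BC,Morris}, and twice differentiability of $\alpha_L$ in \cite{EG}. Prevalence of periodic optimizing measures for expanding systems is studied in \cite{BZ,DLZ,GSZ,HKL}. The use of short paths in a transition graph comes from \cite{BQ}. The functionals of Section \ref{cantor} are invariant distributions, as studied for circle maps in \cite{NT}. Appendix \ref{xray} uses Simon's scaling method \cite{Simon} and a moment argument akin to Boman's \cite{Boman}.

Section \ref{curves} turns twice differentiability into an inequality for the pseudo-orbits of a return map. Section \ref{cantor} shows that this inequality cannot hold on a Cantor set. Theorems \ref{main} and \ref{every} are proved in Section \ref{proofs}. Theorem \ref{mane} is proved in Section \ref{tori}, using a result on the X-ray transform which is left to Appendix \ref{xray}. The letter $C$ denotes constants that may change from line to line.

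\section{Closed curves near the Mather set}\label{curves}
\subsection{Weak KAM theory}
For a closed, piecewise $C^1$ curve $\gamma$ of period $T$, put $A(\gamma)=\int_0^T(L(\gamma,\dot\gamma)+\alpha(L))\,dt$. We recall two facts.
\begin{itemize}
\item[(F1)] The infimum of $A(\gamma)/T$ over all closed curves is zero \cite{Mane}. Hence $\alpha_{L+f}(c)$ is convex and continuous in $(f,c)$, and is Lipschitz in $f$ for the uniform norm.
\item[(F2)] There is a $C^{1,1}$ function $u$ with $H(x,du)\le\alpha(L)$, that is, $L-du+\alpha(L)\ge0$ \cite{Bernard}. For any $C^1$ function with this property, $L-du+\alpha(L)$ vanishes on $\Au(L)$ \cite{Fathi}.
\end{itemize}
So $\Au(L)$ lies in the graph of the Lipschitz vector field $X=\partial_pH(x,du)$, and every invariant probability measure on $\Au(L)$ is minimizing. Integrating the inequality (F2) for $L+f$ against an $L$-minimizing measure $\mu$ gives
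\begin{equation}\label{subgr}
\alpha(L+f)\ge\alpha(L)-\int f\,d\mu .
\end{equation}

\subsection{Regular Lagrangians}
Fix a sequence $(f_j)_{j\ge1}$ of smooth functions on $M$ such that
\begin{itemize}
\item it is dense in $C^1(M)$
\item for each point $x$ and each neighborhood $U$ of $x$, some $f_j$ is nonnegative, positive at $x$, and supported in $U$.
\end{itemize}
Choose $\epsilon_j>0$ with $\epsilon_j\|f_j\|_{C^j}\le2^{-j}$. Let $\PP$ be the law of $\sum t_j\epsilon_jf_j$, where the $t_j$ are independent and uniform in $[-1,1]$.

Put $a_j(s)=\alpha(L+sf_j)$. We say that $L$ is \emph{regular} if, for every $j$,
\begin{itemize}
\item[(R1)] $a_j(s)+a_j(-s)-2a_j(0)=O(s^2)$ as $s\to0$
\item[(R2)] if $a_j$ is constant on $[0,\infty)$, then it is constant on $[-\epsilon,\infty)$ for some $\epsilon>0$.
\end{itemize}

\begin{lemma}\label{ae}
The set of pairs $(f,[\omega])$ such that $L+f-\omega$ is regular is Borel. For each closed form $\omega$, the Lagrangian $L+f-\omega$ is regular for $\PP$-almost every $f$.
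\end{lemma}
\begin{proof}
The first claim follows from the continuity of $\alpha$. Fix $j$, and fix $t_i$ for $i\ne j$. The critical value is a convex function of $t_j$. So (R1) holds for almost every $t_j$, and (R2) fails for at most one. Apply Fubini's theorem.
\end{proof}

\begin{lemma}\label{regular}
Let $L$ be regular. Then
\begin{itemize}
\item there is only one minimizing measure $\mu$, and $\Ma(L)$ is a minimal set
\item $\Au(L)=\Ma(L)$
\item for each $j$ there is $C_j$ such that every closed curve of period $T$ satisfies
\begin{equation}\label{growth}
\Big|\int_0^T f_j(\gamma)\,dt-T\int f_j\,d\mu\Big|\le C_j\sqrt{T\,A(\gamma)} .
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mu$ be minimizing, and put $\bar f_j=\int f_j\,d\mu$. By \eqref{subgr} the Lipschitz function $b(s)=a_j(s)-a_j(0)+s\bar f_j$ is nonnegative. By (R1), $b(s)\le Cs^2$ for all real $s$. Thus $\bar f_j=-a_j'(0)$ does not depend on $\mu$, and $\mu$ is unique. Every nonempty compact invariant subset of $\Ma(L)$ carries a minimizing measure, so $\Ma(L)$ is minimal.

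Applying (F1) to $L+sf_j$ we get
\[
0\le A(\gamma)+s\int_0^T(f_j(\gamma)-\bar f_j)\,dt+Cs^2T\qquad(s\in\R),
\]
which is \eqref{growth}.

Let $x\notin\mathcal M(L)$. Take $f_j\ge0$, positive at $x$ and zero on $\mathcal M(L)$. Then $a_j$ is nonincreasing, so by \eqref{subgr} it is constant on $[0,\infty)$. By (R2) we have $\alpha(L-\epsilon f_j)=\alpha(L)$ for some $\epsilon>0$. So there is $u$ with $L-du+\alpha(L)\ge\epsilon f_j$, and (F2) gives $x\notin\mathcal A(L)$.
\end{proof}

\subsection{Return maps}\label{return}
Let $K\subset\mathcal A(L)$ be a minimal set which is not a fixed point, a periodic orbit, or $M$ itself. Its boundary is invariant under the flow of $X$, so $K$ is nowhere dense. In a chart with coordinates $(r,x)$, take a short segment $\Sigma\subset\{r=0\}$ which meets $K$, has its endpoints outside $K$, and on which $X_1:=dr(X)$ is positive. Then $Z=K\cap\Sigma$ is a Cantor set, which we view as a subset of $\R$.

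The return time $\tau$ is Lipschitz on $Z$, and the return map $g$ is a minimal bi-Lipschitz homeomorphism of $Z$. Since $g$ is induced by a flow on $M$ which preserves $K$, there is $\delta_0>0$ with the following property.
\begin{itemize}
\item[(G)] If $x<y$ are in $Z$ and $y-x\le\delta_0$, then each of $g$, $g^{-1}$ maps $Z\cap[x,y]$ monotonically onto the intersection of $Z$ with a segment.
\end{itemize}

A \emph{chain} of length $n\ge1$ is a sequence $z_0,\dots,z_n$ in $Z$. It is a \emph{cycle} if $z_n=z_0$. Its \emph{defect} is $e=\sum_{i<n}|gz_i-z_{i+1}|^2$, and the sum of a function $F$ along it is $\sum_{i<n}F(z_i)$. For a function $f$ on $M$, let $Pf(z)$ be the integral of $f$ along the orbit from $z$ to $gz$. The map $P$ is continuous from $C^1(M)$ to the Lipschitz functions on $Z$.

\begin{lemma}\label{closing}
To each cycle there corresponds a closed curve $\gamma$, of period $T=\sum_{i<n}\tau(z_i)$, such that
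\[
A(\gamma)\le Ce,\qquad \Big|\int_0^Tf(\gamma)\,dt-\sum_{i<n}Pf(z_i)\Big|\le C\|f\|_{C^1}\sqrt{ne}.
\]
\end{lemma}
\begin{proof}
Fix a small $\tau_0>0$, and let $y\in\Sigma$. On the last time interval of length $\tau_0$ of the orbit from $z_i$ to $gz_i$, add in the chart a correction which grows linearly from $0$ to $y-gz_i$. The integral of $L-du+\alpha(L)$ along the new arc is a nonnegative function of $y$ which vanishes at the interior point $y=gz_i$. It is uniformly $C^{1,1}$, because $du$ contributes only boundary terms. So it is at most $C|y-gz_i|^2$. Take $y=z_{i+1}$ and concatenate the arcs. The second estimate follows from the Cauchy--Schwarz inequality.
\end{proof}

Given a $g$-invariant probability measure $\theta$ on $Z$, let $\F$ be the vector space of Lipschitz functions $F$ on $Z$ such that $\theta(F)=0$ and, for some $C_F$,
\begin{equation}\label{cycle}
\Big|\sum_{i<n}F(z_i)\Big|\le C_F\sqrt{ne}\quad\text{for every cycle.}
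\end{equation}

\begin{lemma}\label{rich}
Assume $L$ is regular, $K=\mathcal M(L)$, and $\theta$ is induced by $\mu$. Then
\begin{itemize}
\item[(D1)] every Lipschitz $F$ with $\theta(F)=0$ is a uniform limit of elements of $\F$ with bounded Lipschitz constants
\item[(D2)] for every locally constant $\sigma:Z\to\{\pm1\}$ there is $F\in\F$ such that $\sigma(x)(F(y)-F(x))\ge y-x$ whenever $x<y$ are close enough.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\int f\,d\mu=\theta(Pf)/\theta(\tau)$. Put $P_0f=Pf-\tau\int f\,d\mu$. By \eqref{growth} and Lemma \ref{closing}, $P_0f_j\in\F$ for all $j$. So for every smooth $f$, the function $P_0f$ is in the closure of $\F$ for the Lipschitz norm.

Let $S$ be smooth with compact support in the interior of $\Sigma$. Let $\chi_\epsilon\ge0$ be smooth, supported in $(0,\epsilon)$, with integral one. For $f(r,x)=\chi_\epsilon(r)S(x)$ and $\epsilon$ small,
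\[
Pf(x)=\int\chi_\epsilon(r)\,\frac{S(Y_rx)}{X_1(r,Y_rx)}\,dr .
\]
Here $Y_r$ is the holonomy of $X$ from $\Sigma$ to the level $r$. It is increasing, has slopes in $[1/2,2]$, and tends to the identity with $r$. So as $\epsilon\to0$, $Pf$ tends uniformly to $S/X_1(0,\cdot)$, with Lipschitz constant at most $C\|S\|_{C^1}$.

For (D1), let $S$ tend uniformly on $Z$ to $X_1(0,\cdot)F$, with $\|S\|_{C^1}$ bounded.

For (D2), let $\kappa>0$. As $Z$ is totally disconnected, we can choose $S$ with $|S|\le\kappa$ and $S'=\sigma$ near $Z$. For small $\epsilon$ and close $x<y$ the formula gives
\[
\sigma(x)\big(P_0f(y)-P_0f(x)\big)\ge(C^{-1}-C\kappa)(y-x),
\]
with $C$ independent of $\kappa$. Take $\kappa$ small, approximate $P_0f$ by an element of $\F$, and multiply by a constant.
\end{proof}

The following remark will be used three times.

\begin{lemma}\label{lattice}
Let $\Delta$ be a line through the origin of $\R^d$, and let $q>p\ge0$. Assume that for every small $\rho>0$ there is $a_\rho\in\Z^d\setminus\{0\}$ with $|a_\rho|\le C\rho^{-p}$ and $\operatorname{dist}(a_\rho,\Delta)\le C\rho^q$. Then $\Delta$ is spanned by an integer vector.
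\end{lemma}
\begin{proof}
The integer bivector $a_\rho\wedge a_{\rho/2}$ is $O(\rho^{q-p})$, so it vanishes for small $\rho$. Hence, for large $j$, the $a_{2^{-j}}$ are nonzero multiples of one primitive vector. The distance from that vector to $\Delta$ is $O(2^{-jq})$, so it is zero.
\end{proof}

\section{Structure of a Cantor section}\label{cantor}
\begin{proposition}\label{key}
Let
\begin{itemize}
\item $Z\subset\R$ be a Cantor set
\item $g$ be a minimal bi-Lipschitz homeomorphism of $Z$ satisfying {\rm(G)}
\item $\theta$ be a $g$-invariant probability measure.
\end{itemize}
Then $\F$ cannot satisfy both {\rm(D1)} and {\rm(D2)}.
\end{proposition}

We assume (D1) and (D2) throughout this section. We first show that $Z$ has box dimension zero, and then that certain values of $\theta$ are rational, which is absurd.

Note that $g$ has no periodic point, and that $\theta$ has full support and no atom. A \emph{gap} is a bounded component $J=(a_J,b_J)$ of $\R\setminus Z$, and we write $F[J]=F(b_J)-F(a_J)$. Let $N=N(\rho)$ be the least number of open intervals of length $\rho$ that cover $Z$. As $\rho\to0$, $N$ tends to infinity and $\rho N$ stays bounded.

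\subsection{Cheap chains}
\begin{lemma}\label{chains}
As $\rho\to0$, any two points of $Z$ are joined by a chain of length at most $3N$ and of defect $o(\rho^2N)$, uniformly in the two points.
\end{lemma}
\begin{proof}
Fix an integer $n_*$, and a nonempty clopen set whose return times are all at least $n_*$. It is the base of a partition of $Z$ into finitely many towers, with clopen levels and heights $n_i\ge n_*$. Cover $Z$ by $N$ open intervals of length $\rho$. For small $\rho$, each interval meets at most one level. In the $i$-th tower choose a level which meets the least number $N_i$ of intervals. Then $\sum n_iN_i\le N$.

Let $Y$ be the union of the chosen levels, and call \emph{cells} its nonempty intersections with the intervals. There are at most $N/n_*$ cells. Draw an arrow from one cell to another if the first return map to $Y$ sends some point of the former into the latter. By minimality this graph is strongly connected.

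To join $x$ to $y$, follow the orbit of $x$ until it enters $Y$. Then follow a path in the graph, without repeated vertex, to a cell containing the last visit to $Y$ of the backward orbit of $y$. Finally follow that orbit to $y$. This needs one jump, smaller than $\rho$, in each cell of the path, so the defect is at most $\rho^2N/n_*$. An arrow from the $i$-th tower to the $j$-th takes time at most $n_i+n_j$, so the length is at most $2N+O(1)$. As $n_*$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{transfer}
Let $F\in\F$. There are functions $w_\rho$ on $Z$ such that, for any fixed $C_0$, uniformly as $\rho\to0$,
\begin{align*}
\sum_{i<n}F(g^ix)&=w_\rho(g^nx)-w_\rho(x)+o(\rho N)&&\text{if } n\le C_0N,\\
w_\rho(x)-w_\rho(y)&=o(\rho N)&&\text{if } |x-y|\le C_0\rho .
\end{align*}
\end{lemma}
\begin{proof}
Fix a base point. For each $x$, Lemma \ref{chains} gives a chain from the base point to $x$ and a chain back. Let $w_\rho(x)$ be the sum of $F$ along the first. By \eqref{cycle}, the sum along the second is $-w_\rho(x)+o(\rho N)$.

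A chain from $x$ to $y$ of length $O(N)$ and defect $O(\rho^2)$ can be completed with these chains into a cycle of length $O(N)$ and defect $o(\rho^2N)$. So the sum of $F$ along it is $w_\rho(y)-w_\rho(x)+o(\rho N)$. This gives the first estimate. For the second, compare the chains $(g^{-1}x,x)$ and $(g^{-1}x,y)$.
\end{proof}

\subsection{The boundary of a hole}
We now describe, in terms of $g$, the boundary of a component of $M\setminus K$. Let $E$ be the set of points of $Z$ which are isolated on one side. By (G) it is $g$-invariant. Each point of $E$, apart from the two extreme ones, bounds exactly one gap.

Let $a\in E$. The gaps bounded by the points $g^ka$ have summable lengths. By (G), there is a unique $\pi_+a\in E$ such that $g^ka$ and $g^k\pi_+a$ bound a common gap for all large $k$. Define $\pi_-a$ in the same way with $k\to-\infty$. The maps $\pi_\pm$ are involutions without fixed points, and they commute with $g$. They fix no orbit, since $\pi_\pm a=g^ja$ implies $g^{2j}a=a$. They agree on every orbit that avoids the extreme points and the ends of the gaps longer than $\delta_0$, hence on all orbits but finitely many.

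So if we start from one orbit in $E$ and apply $\pi_+$ and $\pi_-$ in turn, we run through a finite cycle of distinct orbits $O_1,\dots,O_{2p}$. Put $\varepsilon(a)=(-1)^i$ for $a\in O_i$. Two consecutive orbits of the cycle bound a sequence of gaps, in the future or in the past. We obtain $2p$ sequences $(J^i_k)_{k\ge0}$, which we call \emph{spikes}. In $p$ of them $J^i_{k+1}=gJ^i_k$, and in the others $J^i_{k+1}=g^{-1}J^i_k$. After dropping initial terms, all these gaps are distinct and shorter than $\delta_0$. Their endpoints make up $\bigcup O_i$, except for a finite set $\Omega$.

For a gap $J$ in a spike put $\sigma_J=\varepsilon(b_J)=-\varepsilon(a_J)$. For Lipschitz $F$, define
\[
B(F)=\sum_{a\in\Omega}\varepsilon(a)F(a)+\sum_{i}\sum_{k\ge0}\sigma_{J^i_k}F[J^i_k].
\]
Let $t_i(\rho)$ be the first $k$ with $|J^i_k|\le\rho$. Then $t_i(\rho)\le N$, because the left ends of gaps longer than $\rho$ are more than $\rho$ apart. Let $B_\rho(F)$ be defined as $B(F)$, but with only the terms $k<t_i(\rho)$.

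Thus $B_\rho(F)$ is an alternating sum of Birkhoff sums over $2p$ orbit segments, of length at most $2N+\#\Omega$. The ends of these segments come in pairs, with opposite signs and at distance $O(\rho)$. By Lemma \ref{transfer},
\begin{equation}\label{trunc}
B_\rho(F)=o(\rho N)\qquad(F\in\F).
\end{equation}
In particular $B$ vanishes on $\F$.

\begin{lemma}\label{onehole}
The set $Z$ has Lebesgue measure zero, and all gaps but finitely many belong to the spikes. There is a locally constant $\sigma:Z\to\{\pm1\}$ such that $\sigma_J=\sigma(a_J)$ for every gap $J$ in a spike.
\end{lemma}
\begin{proof}
By (D1) and dominated convergence, $B=\lambda\theta$ on Lipschitz functions, where $\lambda=B(1)$. Let $s=\sum\sigma_J\mathbf 1_J$, the sum being over the gaps in the spikes. Testing against smooth functions, we find $s'=-\lambda\theta$ on $\R\setminus\Omega$, in the sense of distributions. So on each component of $\R\setminus\Omega$, the integer-valued function $s$ agrees almost everywhere with a continuous function, which must be constant.

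If the component meets $Z$, then by minimality it contains gaps of the spikes, so the constant is $\pm1$. Since $s$ vanishes on $Z$ and on the remaining gaps, the first two claims follow. The constants define $\sigma$ on $Z\setminus\Omega$. It extends to a locally constant function on $Z$ because $\Omega\subset E$.
\end{proof}

\subsection{The gaps shrink fast}
Put $t(\rho)=\sum_it_i(\rho)$ and $\ell(\rho)=\sum_i\sum_{k\ge t_i(\rho)}|J^i_k|$.

\begin{lemma}\label{thin}
We have $N\le\rho^{-o(1)}$, $\ell(\rho)\le\rho^{1-o(1)}$, and $\sum_kk|J^i_k|<\infty$.
\end{lemma}
\begin{proof}
Take $F\in\F$ as in (D2), for the function $\sigma$ of Lemma \ref{onehole}. By \eqref{trunc}, for small $\rho$,
\[
\ell(\rho)\le B(F)-B_\rho(F)=o(\rho N).
\]
Remove from the convex hull of $Z$ the gaps which are not in the spikes, and the $J^i_k$ with $k<t_i(\rho)$. There remain at most $t(\rho)+C$ segments, of total length $\ell(\rho)$. Therefore $N\le\ell(\rho)/\rho+t(\rho)+C$. It follows that $N=O(t(\rho))$ and $\ell(\rho)=o(\rho\,t(\rho))$.

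The gaps $J^i_k$ with $t_i(\rho)\le k<t_i(\rho/2)$ are longer than $\rho/2$, so
\[
t(\rho/2)-t(\rho)\le2\ell(\rho)/\rho=o(t(\rho)).
\]
Hence $t(\rho)\le\rho^{-o(1)}$, which gives the first two claims. For large $k$ and $\rho=k^{-6}$ we have $t(\rho)\le k$, so $|J^i_k|\le\ell(\rho)\le k^{-3}$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
By the pigeonhole principle, for each $\rho$ there are $z\in Z$ and $1\le n\le N$ with $|g^nz-z|<\rho$. Put
\[
\nu=\sum_{i<n}\delta_{g^iz}-n\theta,\qquad V(J)=\nu\big((-\infty,a_J]\big).
\]
The measure $\nu$ has total mass zero, and $g_*\nu-\nu=\delta_{g^nz}-\delta_z$. By \eqref{cycle},
\begin{equation}\label{small}
|\nu(F)|\le C_F\sqrt n\,\rho\le\rho^{1-o(1)}\qquad(F\in\F).
\end{equation}

Cut $Z$ along finitely many gaps into pieces of diameter at most $\delta_0$. Choose $k_0$ such that no $J^i_k$ with $k\ge k_0$ is one of these gaps. Let $\mathcal J$ be the finite set formed by
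\begin{itemize}
\item the gaps which are not in the spikes, and the $J^i_k$ with $k\le k_0$
\item the gaps adjacent to a piece, or to the image of a piece under $g^{\pm1}$.
\end{itemize}
Put $D=\max_{J\in\mathcal J}|V(J)|$.

Let $k\ge k_0$. The gap $J^i_k$ lies inside a piece; let $U$ be the part of that piece to its left. By (G), the map $g^{\pm1}$ which sends $J^i_k$ to $J^i_{k+1}$ sends $U$ onto the part $U'$ of $Z$ between $J^i_{k+1}$ and an end of the image of the piece. Suppose $\rho$ is small and $k+1<t_i(\rho)$. Then the gaps adjacent to $U$ and $U'$ are longer than $\rho$, so they do not separate $z$ from $g^nz$. Hence $\nu(U)=\nu(U')$, that is,
\begin{equation}\label{rec}
V(J^i_{k+1})-V(J')=\pm\big(V(J^i_k)-V(J'')\big).
\end{equation}
Here each of $J',J''$ is in $\mathcal J$ or is an unbounded component of $\R\setminus Z$, where $V=0$. By induction,
\begin{equation}\label{linear}
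|V(J^i_k)|\le(2k+1)D\qquad(k<t_i(\rho)).
\end{equation}

We claim that $D\le\rho^{1/2}$ for all small $\rho$. Otherwise, take a sequence $\rho\to0$ along which $D>\rho^{1/2}$. By \eqref{linear} we may assume that $V(J)/D$ has a limit $v(J)$ for every gap $J$. We have $|v(J^i_k)|\le2k+1$, and $\max_{\mathcal J}|v|=1$.

Since $Z$ has measure zero, every Lipschitz function satisfies
\[
\nu(F)=-\sum_JV(J)F[J].
\]
The gaps $J^i_k$ with $k\ge t_i(\rho)$ contribute $O(n\ell(\rho))=o(D)$. By Lemma \ref{thin} and dominated convergence, $\nu(F)/D$ tends to $-\sum_Jv(J)F[J]$. This functional vanishes on the constants, and on $\F$ by \eqref{small}. By (D1) and dominated convergence, it vanishes on all Lipschitz functions. Taking for $F$ the indicator function of $Z\cap(-\infty,a_J]$ gives $v(J)=0$ for every $J$. This contradiction proves the claim.

Put $\theta_J=\theta((-\infty,a_J])$. Then $V(J)=n_J-n\theta_J$, where $0\le n_J\le n$ is an integer. The integer vector $(n,(n_J)_{J\in\mathcal J})$ has norm at most $\rho^{-o(1)}$, and lies within $C\rho^{1/2}$ of the line spanned by $(1,(\theta_J)_{J\in\mathcal J})$. By Lemma \ref{lattice} there is an integer $Q\ge1$ with $Q\theta_J\in\Z$ for all $J\in\mathcal J$.

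Since $\theta$ is invariant, the numbers $\theta_J$ satisfy \eqref{rec} for all $k\ge k_0$, with the values $0$ and $1$ on the unbounded components. So $Q\theta_J\in\Z$ for every gap. But there are infinitely many gaps, and the numbers $\theta_J\in[0,1]$ are distinct because $\theta$ has full support. This is a contradiction. \qed

\section{Proof of the main theorem}\label{proofs}
\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{ae} and Fubini's theorem, it suffices to treat a regular Lagrangian $L$ and the class zero. By Lemma \ref{regular}, $\Au(L)=\Ma(L)$ and this set is minimal. By Lemma \ref{rich} and Proposition \ref{key}, its projection is a fixed point, a periodic orbit, or $M$.

In the last case $M$ carries a minimal flow, so its Euler characteristic is zero. It is not the Klein bottle, on which every flow without fixed points has a closed orbit, by Kneser's theorem. So $M$ is the torus. \qed

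\subsection{Proof of Theorem \ref{every}}
By Alexandrov's theorem we may assume that $\alpha_L$ is twice differentiable at $c\in\mathcal C$. Let $h$ be its derivative there. We first show that $h$ is 1-irrational, and we may suppose $h\neq0$.

The set $\mathcal M_L(c)$ contains a minimal set $K$ of upper box dimension less than $5/3$. If $K$ is a periodic orbit, we are done, since every $c$-minimizing measure has homology $h$. Otherwise, apply Subsection \ref{return} to $L-\omega$, where $[\omega]=c$. A flow box of $K$ is bi-Lipschitz equivalent to $Z\times[0,1]$, so $N(\rho)\le\rho^{-d}$ for some $d<2/3$ and all small $\rho$. The pigeonhole principle and Lemma \ref{closing} give a closed curve $\gamma$ with $C^{-1}\le T\le C\rho^{-d}$ and $A(\gamma)\le C\rho^2$.

For $|c'|\le1$ we have $\alpha_L(c+c')\le\alpha_L(c)+\langle c',h\rangle+C|c'|^2$. So (F1) yields
\[
\langle c',[\gamma]-Th\rangle\le A(\gamma)+CT|c'|^2 .
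\]
Taking $|c'|=\rho/\sqrt T$ we get $|[\gamma]-Th|\le C\rho^{1-d/2}$. In particular $[\gamma]\ne0$ for small $\rho$. As $1-d/2>d$, Lemma \ref{lattice} shows that $h$ is 1-irrational.

By Theorem \ref{Massart}, it remains to see that almost every such $c$ is in the relative interior of $\mathcal L(h)$. When $h=0$, this holds because almost every point of the convex set $\mathcal L(0)$ is an interior point.

Now fix an integer class $h_0\ne0$, and consider the $c$ for which $h$ is a nonzero multiple of $h_0$. Such a $c$ minimizes $\alpha_L$ on the hyperplane $\Pi=c+h_0^\perp$. The minimizers form a convex subset of $\Pi$, which is contained in $\mathcal L(h)$. By Fubini's theorem, almost every such $c$ is interior to this subset in $\Pi$. Finally $\alpha_L$ is constant on $\mathcal L(h)$ by \cite{Carneiro}, so $\mathcal L(h)\subset\Pi$. There are countably many $h_0$, and the theorem follows. \qed

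\section{Invariant tori and Ma\~n\'e's conjecture}\label{tori}
In this section $L$ is smooth. Absorbing a closed form into $L$, we take $c=0$. We use the following facts from \cite{CI}; see also \cite[Lemma 2.1]{Two} and \cite[Section 1]{Contreras}.
\begin{itemize}
\item If the Mather set contains a periodic orbit or a fixed point, an arbitrarily $C^\infty$-small potential makes it hyperbolic and equal to the whole Aubry set.
\item The potentials for which the Aubry set is one hyperbolic periodic orbit or fixed point form an open subset of $C^2(M)$.
\end{itemize}
So we need only show that the smooth potentials whose Mather set contains a periodic orbit or a fixed point are dense in $C^\infty(M)$. When $M$ is not the torus, this follows from Theorem \ref{main}.

From now on $M$ is the torus. We argue by contradiction, and assume that for some finite $k\ge2$, an open ball $\mathcal B$ of $C^k(M)$ contains no such smooth potential. The idea is that a potential can imitate a change of cohomology class, and that a change of class moves the rotation vector.

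\subsection{The direction of rotation is locked}
Let $f\in\mathcal B$ be smooth. The subgradients of $\alpha_{L+f}$ at zero form a convex set, which by Proposition \ref{CMP} contains no 1-irrational class. So they lie in one half-line of irrational slope. This half-line depends continuously on $f$, hence is constant. Let $\omega$ be a smooth closed form whose class is nonzero and vanishes on it. Then
\begin{equation}\label{lock}
\alpha_{L+f}(0)\le\alpha_{L+f}(s[\omega])\qquad(s\in\R).
\end{equation}
By continuity, this holds for all $f\in\mathcal B$.

By Theorem \ref{main}, after adding a smooth potential to $L$ and translating $\mathcal B$, we may assume that $0\in\mathcal B$, that $\mathcal M(L)=M$, and that the flow of $X$ is minimal. We also normalize $\alpha(L)=0$. Then $H(x,du)=0$, and the graph $\G$ of $du$ is invariant.

A minimal flow on the torus has a smooth simple closed transversal $\Sigma$, which meets every orbit. Take coordinates $(t,x)\in[-t_0,t_0]\times\T$ on a collar of $\Sigma=\{t=0\}$, with $dt(X)>0$. Near $\G$, the set $\{H=0\}$ is a smooth hypersurface. By strict convexity, its part over $\Sigma$ is parametrized by $z=(x,v)$, where $v=dx/dt$ is the slope of the orbit. In these coordinates $\G$ cuts out the graph $\Lambda$ of a Lipschitz function $q:\T\to\R$.

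For $z$ near $\Lambda$, the orbit of $z$ crosses the collar along a curve $t\mapsto(t,\xi(t,z))$. The integral of a potential $f$ along this crossing is
\[
\Ra f(z)=\int_{-t_0}^{t_0}f(t,\xi(t,z))\,\lambda(t,z)\,dt .
\]
The functions $\xi$ and $\lambda>0$ are smooth, with $\xi(0,z)=x$ and $\partial_t\xi(0,z)=v$. The next result is proved in Appendix \ref{xray}.

\begin{proposition}\label{onto}
There is a smooth function $\Xi$, depending only on $\xi$ and $\lambda$, with the following property. Assume that either
\begin{itemize}
\item[(a)] $q$ is not $C^\infty$ on any interval
\item[(b)] or $q$ is $C^\infty$ and is not a solution of $q''=\Xi(x,q,q')$.
\end{itemize}
Then for every $l\ge1$ and every $C^{l+6}$ function $F$ near $\Lambda$, there is $f\in C^l(M)$, supported in the collar, such that $\Ra f-F$ and its first derivatives vanish on $\Lambda$.
\end{proposition}

We may assume that (a) or (b) holds. Indeed, if $q$ is smooth on an interval, then $\G$ is smooth on a nonempty open invariant set, hence everywhere. Suppose moreover that $q$ solves the differential equation. Add to $u|_\Sigma$ a $C^\infty$-small function whose first nonzero derivative at some point $x_0$ is the third. With this initial value, solve $H(x,d\tilde u)=0$ near the collar by the method of characteristics. Extend $\tilde u-u$ to a small smooth function on $M$.

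The potential $f=H(x,d\tilde u)$ is small and vanishes near the collar. Replace $L$ and $u$ with $L+f$ and $\tilde u$. This changes $q''(x_0)$, but not $q(x_0)$, $q'(x_0)$ or $\Xi$. So (b) now holds. The inequality \eqref{lock} still holds for all $C^k$-small potentials, and every orbit of $X$ still meets $\Sigma$. We shall not use minimality again.

\subsection{A potential imitates a closed form}
Let $\partial_H$ be the derivative along the Hamiltonian flow of $H$. Call a function $Q$ on $T^*M$ \emph{negligible} if, at every point of $\G$, we have $Q=0$ and $\partial_pQ\in\R X$.

\begin{lemma}\label{split}
For every $l\ge3$ there is $m$ such that every $F\in C^m(T^*M)$ can be written $F=f+\partial_HW+Q$, where $f\in C^l(M)$, $W\in C^l(T^*M)$ has compact support, and $Q$ is negligible.
\end{lemma}
\begin{proof}
Work in $\{H=0\}$, near $\G$. Cut the orbits at their passages through $\{t=-t_0\}$. Each of the resulting segments crosses $\Sigma$ once, at a point $z$. Let $\bar F(z)$ be the integral of $F$ along that segment. Proposition \ref{onto} gives $f$ such that $\bar F-\Ra f$ vanishes on $\Lambda$ with its first derivatives.

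Take $\chi\in C_c^\infty((-t_0,t_0))$ with integral one. Put $Q_0=\chi(t)\lambda^{-1}(\bar F-\Ra f)(z)$ over the collar, and $Q_0=0$ elsewhere. The integral of $F-f-Q_0$ along each segment is zero. So integrating from $\{t=-t_0\}$ defines a $C^l$ function $W$ near $\G$ in $\{H=0\}$, with $\partial_HW=F-f-Q_0$.

Extend $W$ to a compactly supported function on $T^*M$, and put $Q=F-f-\partial_HW$. Near $\G$ in $\{H=0\}$ we have $Q=Q_0$. So on $\G$ we have $Q=0$ and $dQ\in\R\,dH$, and $Q$ is negligible.
\end{proof}

For small $s$, consider
\[
J_s=\big(H(x,p-s\omega)-f^s(x)\big)\circ\Psi_s,\qquad f^s=sf^{(1)}+s^2f^{(2)}+s^3f^{(3)} .
\]
Here $\Psi_s$ is the composition, for $j=1,2,3$, of the time $s^j$ Hamiltonian flows of compactly supported functions $W_j$. With a suitable sign convention, the coefficient of $s^j$ in the Taylor expansion of $J_s$ is $F_j-f^{(j)}-\partial_HW_j$, where $F_j$ depends only on the $f^{(i)}$ and $W_i$ with $i<j$.

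We choose $f^{(j)}$ and $W_j$ successively by Lemma \ref{split}. Each step loses finitely many derivatives, and $F_1$ is smooth. So we can make all these functions as regular as we need, and in particular $C^{k+10}$. Then, uniformly on compact sets,
\begin{equation}\label{normal}
J_s=H+sQ_1+s^2Q_2+s^3Q_3+O(s^4),\qquad Q_j\text{ negligible.}
\end{equation}

For small $s$ the Hamiltonian $J_s$ is Tonelli. A Hamiltonian diffeomorphism preserves the action and the homology class of invariant measures, since it changes the Liouville form and the closed forms by exact forms. So the $\alpha$-function of $J_s$ is $c\mapsto\alpha_{L+f^s}(c-s[\omega])$. By \eqref{lock} and \eqref{normal},
\begin{equation}\label{flat}
\alpha_{J_s}(s[\omega])\le\alpha_{J_s}(0)\le\max_\G J_s\le Cs^4 .
\end{equation}

\subsection{Proof of Theorem \ref{mane}}
By \eqref{flat} and (F2), there is a closed Lipschitz form $\zeta$ of class $s[\omega]$ with $J_s(x,du+\zeta)\le Cs^4$. By superlinearity, $\zeta$ is bounded independently of $s$. For some $\kappa>0$, Taylor's formula gives
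\[
H(x,du+\zeta)\ge\zeta(X)+2\kappa|\zeta|^2,\qquad |Q_j(x,du+\zeta)|\le C\big(|\zeta(X)|+|\zeta|^2\big).
\]
Together with \eqref{normal}, this yields $\zeta(X)+\kappa|\zeta|^2\le Cs^4$ for small $s$ of either sign. Hence $\zeta(w)\le Cs^4+C|w-X|^2$ for every tangent vector $w$. For every closed curve $\gamma$ of period $T$ we obtain
\[
s\int_\gamma\omega\le Cs^4T+C\int_0^T|\dot\gamma-X(\gamma)|^2\,dt .
\]

For each small $\rho$, some orbit of $X$ starting on $\Sigma$ comes back to $\Sigma$ within distance $\rho$ of its starting point, in time $T\le C/\rho$. Close it up as in Lemma \ref{closing}. The resulting curve $\gamma$ satisfies $\int|\dot\gamma-X|^2\le C\rho^2$, and $[\gamma]\ne0$ because $\gamma$ crosses $\Sigma$ positively. Taking $s=\pm\rho^{3/4}$ gives
\[
\Big|\int_\gamma\omega\Big|\le C\rho^{5/4},\qquad |[\gamma]|\le C\rho^{-1}.
\]
By Lemma \ref{lattice}, the kernel of $[\omega]$ is spanned by an integer class. But this kernel has irrational slope. This contradiction proves the theorem. \qed

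\section{Examples}\label{examples}
\subsection{}
The potential cannot be omitted from Theorem \ref{main}. In \cite[Section 4]{AvsM} there is a Lagrangian on the sphere, where $H^1=\{0\}$, whose Mather set is a fixed point and whose projected Aubry set is the whole sphere. This example also shows why Theorem \ref{every} excludes fixed points.

\subsection{}
The third case of Theorem \ref{main} occurs with positive probability. Take $L=\frac12|v|^2$ on the flat torus. For every $f$ in a $C^\infty$ neighborhood of zero, the KAM theorem gives a set of classes $c$ of positive measure for which $\Ma_{L+f}(c)$ is an invariant graph with quasi-periodic flow. So on the torus, ``open and dense'' in Theorem \ref{mane} cannot be replaced with ``almost every''.

\appendix
\section{The X-ray transform along a Lipschitz graph}\label{xray}
We prove Proposition \ref{onto}. Let $\mathcal T$ be the space of distributions on $\T\times\R$ that annihilate every smooth function vanishing on $\Lambda$ together with its first derivatives. Such distributions are supported in $\Lambda$. Write $\Ra^*T(f)=\langle T,\Ra f\rangle$.

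\subsection{Injectivity}
\begin{lemma}\label{inj}
For a suitable $\Xi$, under {\rm(a)} or {\rm(b)}, the map $\Ra^*$ is injective on $\mathcal T$.
\end{lemma}
\begin{proof}
Let $T\in\mathcal T$ be nonzero, with $\Ra^*T=0$. Then $\langle T,\lambda(t,\cdot)\,a(\xi(t,\cdot))\rangle=0$ for every $a\in C^\infty(\T)$ and every $|t|<t_0$. Replace $T$ with $\lambda(0,\cdot)T$, and differentiate $j$ times at $t=0$. We get
\begin{equation}\label{hier}
\Big\langle T,\ v^ja^{(j)}(x)+\sum_{i<j}P_{ij}(x,v)\,a^{(i)}(x)\Big\rangle=0\qquad(j\ge0),
\end{equation}
where the $P_{ij}$ are smooth and depend only on $\xi$ and $\lambda$.

\textbf{Case (b).} Since $q$ is smooth and $T\in\mathcal T$, there are distributions $T_0,T_1$ on $\T$ with
\[
\langle T,F\rangle=\langle T_0,F(x,q(x))\rangle+\langle T_1,\partial_vF(x,q(x))\rangle .
\]
Put $p_{ij}(x)=\partial_vP_{ij}(x,q(x))$. For $j=0,1,2$, equation \eqref{hier} gives in turn
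\[
T_0=0,\qquad T_1'=p_{01}T_1,\qquad 2(qT_1)''-(p_{12}T_1)'+p_{02}T_1=0 .
\]
So $T_1$ is smooth and nowhere zero. Substitute the second equation into the third, and divide by $2T_1$. The result has the form $q''=\Xi(x,q,q')$. This defines $\Xi$, and contradicts (b).

\textbf{Case (a).} We first show that the moments $a\mapsto\langle T,a(x)v^j\rangle$ are smooth functions $m_j$. Let $\ell_0$ be the order of $T$. Suppose that for some $\sigma$ and $\ell$,
\begin{equation}\label{boot}
|\langle T,e^{iKx}F\rangle|\le C|K|^\sigma\|F\|_{C^\ell}\qquad(K\in2\pi\Z\setminus\{0\}).
\end{equation}
This is true with $\sigma=\ell=\ell_0$. We show that it then holds with $\sigma-1/2$ and a larger $\ell$.

Taking $a=(iK)^{-j}e^{iKx}b(x)$ in \eqref{hier} gives
\[
|\langle T,e^{iKx}b\,v^j\rangle|\le C_j|K|^\sigma\sum_{r=1}^j|K|^{-r}\|b\|_{C^{\ell+r}} .
\]
Put $\delta=|K|^{-1/(2\ell+2)}$, and let $q_\delta$ be a mollification of $q$ at scale $\delta$. Let $F$ have norm at most one in $C^{\ell'}$, with $\ell'$ large. Write its Taylor polynomial of degree $d$ in $v$, at $v=q_\delta(x)$, as $\sum_{j\le d}b_j(x)v^j$. The $C^r$ norms of the $b_j$ are $O(\delta^{-r})$, so the polynomial contributes $O(|K|^{\sigma-1/2})$.

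Cut off the remainder to an $O(\delta)$-neighborhood of $\Lambda$. Its $C^{\ell_0}$ norm is then $O(\delta^{d+1-\ell_0})$, so it contributes $O(|K|^{\ell_0}\delta^{d+1-\ell_0})$. For large $d$ this is also $O(|K|^{\sigma-1/2})$. By induction \eqref{boot} holds for every $\sigma$, and the $m_j$ are smooth.

Now consider the smooth functions $\Theta_j(x,y)=\sum_r\binom jr(-y)^{j-r}m_r(x)$. They satisfy $\partial_y\Theta_{j+1}=-(j+1)\Theta_j$. If $a_\delta$ is an approximate identity of width $\delta$ at $x_0$, then
\[
\Theta_j(x_0,q(x_0))=\lim_{\delta\to0}\big\langle T,\ a_\delta(x)(v-q(x_0))^j\big\rangle .
\]
As $q$ is Lipschitz, the test function may be cut off to $|v-q(x_0)|\le C\delta$, and the pairing is $O(\delta^{j-1-\ell_0})$. So $\Theta_j(x,q(x))\equiv0$ for $j>\ell_0+1$. This cannot hold for every $j$, for then all the moments, and hence $T$, would vanish.

Let $j$ be the largest index for which $\Theta_j(x,q(x))\not\equiv0$. On some interval we have $\Theta_{j+1}(x,q(x))=0$ and $\partial_y\Theta_{j+1}(x,q(x))\ne0$. By the implicit function theorem $q$ is smooth there, which contradicts (a).
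\end{proof}

\subsection{An a priori estimate}
Let $\mathcal H$ be the Sobolev space $H_0^{l+2}$ of the collar. Extended by zero, its elements are $C^l$ on $M$. Put $s=l+5/2$ and $m=l+6$. For $z\in\T\times\R$ and $0<r\le1/4$, set
\[
T^{z,r}(\psi)=r^s\big\langle T,\psi((\cdot-z)/r)\big\rangle .
\]
Let $\|T\|$ be the supremum of $|T^{z,r}(\psi)|$ over all $z$ and $r$, and all smooth $\psi$ supported in the unit disc with $\|\psi\|_{C^m}\le1$.

On each fixed compact set, $T$ and its rescalings $T^{z,r}$ with $r$ small are bounded by $C\|T\|$ in the dual of $C^{m-1}$. Indeed, write $\psi=\sum_{\nu\ge0}\psi_\nu$ with $\|\psi_\nu\|_{C^j}\le C2^{\nu(j-m+1)}\|\psi\|_{C^{m-1}}$ for $j\le m$. Then cut $\psi_\nu$ into $O(4^\nu)$ pieces supported in discs of radius $2^{-\nu}$. The resulting series $\sum2^{\nu(s+3-m)}$ converges.

Let $\mathcal T_0\subset\mathcal T$ be spanned by the Dirac masses at the points of $\Lambda$ and by their first derivatives. Its elements have finite norm.

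\begin{lemma}\label{apriori}
Under {\rm(a)} or {\rm(b)}, we have $\|T\|\le C\|\Ra^*T\|_{\mathcal H^*}$ for all $T\in\mathcal T_0$.
\end{lemma}
\begin{proof}
Otherwise there are $T_n\in\mathcal T_0$ with $\|T_n\|=1$ and $\|\Ra^*T_n\|_{\mathcal H^*}\to0$. Choose $z_n,r_n,\psi_n$, as in the definition of the norm, with $|T_n^{z_n,r_n}(\psi_n)|\ge1/2$. The $\psi_n$ form a relatively compact set in $C^{m-1}$.

If $r_n$ does not tend to zero, a subsequence of $T_n$ converges to a nonzero $T\in\mathcal T$ with $\Ra^*T=0$. This contradicts Lemma \ref{inj}.

So $r_n\to0$. Moving $z_n$ by at most $r_n$, and translating $\psi_n$ accordingly, we may assume $z_n\in\Lambda$. Along a subsequence, $z_n\to z_\infty$ and $T_n^{z_n,r_n}$ converges to a nonzero distribution $T_\infty$ on $\R^2$. It is supported in the cone $|y_2|\le\operatorname{Lip}(q)|y_1|$. For each test function $\psi$, the definition of the norm gives
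\begin{equation}\label{scale}
|\langle T_\infty,\psi(\cdot/r)\rangle|\le C_\psi\,r^{-s}\qquad\text{for all }r>0 .
\end{equation}

Take $a\in C_c^\infty(\R)$ and a smooth $\chi$ supported in a small neighborhood of zero. Put
\[
f_n(t,x)=\chi(t)\,a\big((x-\xi(t,z_n))/r_n\big).
\]
Then $\|f_n\|_{\mathcal H}\le Cr_n^{-l-2}$, so $r_n^s\langle T_n,\Ra f_n\rangle\to0$. For small $t$, the map $x\mapsto\xi(t,(x,q(x)))$ is uniformly bi-Lipschitz. Hence the support of $\Ra f_n$ meets $\Lambda$ only within $O(r_n)$ of $z_n$. Moreover, in $C^\infty$ on compact sets,
\[
\Ra f_n(z_n+r_ny)\longrightarrow\int\chi(t)\lambda(t,z_\infty)\,a\big(\partial_x\xi(t,z_\infty)\,y_1+\partial_v\xi(t,z_\infty)\,y_2\big)\,dt .
\]
So $T_\infty$ annihilates this limit. Now $\partial_x\xi=1+O(t^2)$ and $\partial_v\xi=t+O(t^2)$, while $\chi$ and $a$ are arbitrary. It follows that $\langle T_\infty,a(y_1+\beta y_2)\rangle=0$ for all $a$ and all small $\beta$.

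Differentiating in $\beta$ gives $\langle T_\infty,a^{(j)}(y_1)y_2^j\rangle=0$. So each moment $a\mapsto\langle T_\infty,a(y_1)y_2^j\rangle$ is a polynomial in $y_1$. Consequently $\langle T_\infty,a(y_1/r)(y_2/r)^j\rangle$ is a Laurent polynomial in $r$. Since $T_\infty$ is supported in a cone, \eqref{scale} bounds it by $Cr^{-s}$ on $(0,\infty)$. As $s$ is not an integer, it vanishes. Thus all the moments of $T_\infty$ are zero, and $T_\infty=0$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{onto}}
Let $F$ be of class $C^{l+6}$. By Lemma \ref{apriori}, for $T\in\mathcal T_0$ we have
\[
|\langle T,F\rangle|\le C\|T\|\le C\|\Ra^*T\|_{\mathcal H^*}.
\]
By the Hahn--Banach theorem and the reflexivity of $\mathcal H$, there is $f\in\mathcal H$ with $\langle T,\Ra f\rangle=\langle T,F\rangle$ for all $T\in\mathcal T_0$. This says that $\Ra f-F$ and its first derivatives vanish on $\Lambda$. \qed

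\end{document}
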